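\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Op}{\operatorname{Op}}
\def\<{\langle}\def\>{\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title[Quasilinear wave equations with critical regularity]
{Local energy estimates with moving centers and quasilinear wave equations with critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
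We study systems of quasilinear wave equations
\[ g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=Q(u;\pa u,\pa u) \]
on $\R^{1+n}$. When the dimension is large ($n\ge 6000$), we prove global well-posedness for data which are small in the scale invariant space $\dot B^{n/2}_{2,1}\times\dot B^{n/2-1}_{2,1}$. No symmetry, weighted norm or null condition is required, and the space is optimal among $L^2$ based Besov spaces. The main tool is a global local energy estimate, with an arbitrarily moving center and no loss of derivatives, for metrics of critical regularity. As an application, Minkowski space is stable in these dimensions under a scale invariant smallness condition.
\end{abstract}

\keywords{Quasilinear wave equations, critical regularity, local energy estimates, Einstein vacuum equations}
\subjclass[2020]{35L72, 35L15, 35B30, 83C05}
\maketitle

\section{Introduction}
This paper is about the Cauchy problem
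\begin{equation}\label{eq:main}
g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=Q(u;\pa u,\pa u),\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1),
\end{equation}
on $\R^{1+n}$. The unknown $u$ is real and vector valued, $\pa=(\pa_t,\nabla)$, and $Q$ is quadratic in $\pa u$. The scalar functions $g^{\alpha\beta}$ and the coefficients of $Q$ are smooth near $u=0$, and $g(0)$ is the Minkowski metric. The equation is invariant under $u\mapsto u(\la t,\la x)$, so its critical regularity is $s_c=n/2$.

For the semilinear model with radial data and $n=3$, Hidano, Jiang, Lee and Wang \cite{HJLW} reached every $s>s_c$ by means of local energy estimates. They presented their equation as a model for the Einstein equations, and for power type nonlinearities they asked whether smallness of a critical norm implies global existence. We take up that question for the quasilinear system \eqref{eq:main} itself, without symmetry.

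\subsection{Quadratic quasilinear wave equations}
When $g$ is constant and the dimension is not too small, the problem is well understood. Tataru \cite{Ta99} obtained local well-posedness for $s>n/2$ when $n\ge5$, and Sterbenz \cite{St} obtained global solutions for small data in the critical Besov space when $n\ge6$.

When $g$ depends on $u$, the literature stops well above $s_c$. The energy method requires $s>n/2+1$. Following Bahouri--Chemin \cite{BC}, Tataru \cite{Ta02} lowered this to $s>n/2+2/3$ for $n\ge3$. Smith--Tataru \cite{ST} reached $s>(n+1)/2$ for $n=3,4,5$; see also Klainerman--Rodnianski \cite{KR}. For the Einstein equations with $n=3$, Klainerman--Rodnianski--Szeftel \cite{KRS} reached $s_c+1/2$. For time-like minimal surfaces, Ai--Ifrim--Tataru \cite{AIT} used the null condition to gain a quarter of a derivative over \cite{ST}. These results are local in time. Global results, from Klainerman \cite{Kl85} to the recent work \cite{ZZ}, ask for more derivatives and for decay or angular regularity. For radial data, Wang \cite{W} treated every $s>s_c$. As is pointed out in the introduction of \cite{KRS}, critical well-posedness for quasilinear hyperbolic problems had been established only in one space dimension or in spherical symmetry.

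Our main result reaches the critical regularity. We use the norms $\|f\|_{\dot B^s_{2,1}}=\sum_{\la\in2^{\mathbb Z}}\la^s\|P_\la f\|_{L^2}$, where $P_\la$ are Littlewood--Paley projections. For $s>0$, $B^s_{2,1}=L^2\cap\dot B^s_{2,1}$.

\begin{thm}\label{thm:main}
Let $n\ge6000$. There are $\ep_0,C>0$, depending only on $n$, $g$ and $Q$, with the following properties. Let $\mathcal D$ be the set of $(u_0,u_1)\in B^{n/2}_{2,1}\times B^{n/2-1}_{2,1}$ such that
\begin{equation}\label{eq:small}
\|(\nabla u_0,u_1)\|_{\dot B^{n/2-1}_{2,1}}\le\ep_0 .
\end{equation}
\begin{enumerate}
\item[(i)] For data in $\mathcal D\cap H^\infty$, the problem \eqref{eq:main} has a unique global solution $u\in C^\infty(\R;H^\infty)$, and
\[ \sup_{t\in\R}\|\pa u(t)\|_{\dot B^s_{2,1}}\le C\|\pa u(0)\|_{\dot B^s_{2,1}},\qquad 1\le s\le n. \]
\item[(ii)] Any two such solutions satisfy
\[ \sup_{t\in\R}\|\pa(u-u')(t)\|_{L^2}\le C\|\pa(u-u')(0)\|_{L^2}. \]
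\item[(iii)] The map $(u_0,u_1)\mapsto\pa u$ extends uniquely to a continuous map from $\mathcal D$ to $C_b(\R;B^{n/2-1}_{2,1})$. The extension gives a global solution of \eqref{eq:main} for all data in $\mathcal D$.
\end{enumerate}
\end{thm}

Only the scale and translation invariant norm in \eqref{eq:small} is assumed to be small. Some further comments are in order.

\begin{rem}
The theorem fails if $\dot B^{n/2-1}_{2,1}$ is replaced in \eqref{eq:small} by $\dot B^{n/2-1}_{2,q}$ with $q>1$, for instance by $\dot H^{n/2-1}$. Consider Nirenberg's equation $(\pa_t^2-\Delta)u=|\pa_tu|^2-|\nabla u|^2$ with $u_0=0$. Then $1-e^{-u}=|D|^{-1}\sin(t|D|)u_1$. The value of the right side at $(t,x)=(1,0)$ is an unbounded functional on $\dot B^{n/2-1}_{2,q}$, so it equals $1$ for some arbitrarily small Schwartz function $u_1$.
\end{rem}

\begin{rem}
If $g^{\alpha\beta}(\pa\phi)\pa_\alpha\pa_\beta\phi=0$, then $u=\pa\phi$ solves a system of the form \eqref{eq:main}. Hence (i) also gives global regularity, under a critical smallness condition, for such equations. They include time-like minimal surfaces and irrotational compressible flow.
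\end{rem}

\begin{rem}
Some restriction on $n$ is needed. Concentration along light rays causes ill-posedness below the exponent $(n+5)/4$ (see \cite{Ld,FW}), which exceeds $s_c$ when $n\le4$. The number $6000$ comes from wasteful choices of exponents in Section \ref{sec:LE}. We have not tried to optimize it, and we do not settle the remaining dimensions. For rough data, we claim uniqueness only among limits of smooth solutions.
\end{rem}

\subsection{Local energy estimates with moving centers}
Without symmetry there is no preferred origin for a Morawetz estimate. We therefore choose the worst center at each time. Put $\kappa=292$ and
\[ \|f\|_{E_\mu}=\mu^{n/2}\sup_{y\in\R^n}\big\|\<\mu(x-y)\>^{-\kappa}f\big\|_{L^2_x}. \]
What matters is that $\kappa$ does not depend on $n$. When $n$ is much larger than $\kappa$, a function of frequency $\mu$ can come near its $E_\mu$ norm only on a sparse set, and its restriction to a narrow frequency sector is very small.

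Fix two open annuli $\mathcal C_0\Subset\mathcal C_1\Subset\R^n\setminus\{0\}$ centered at the origin.

\begin{thm}\label{thm:LE}
Let $n\ge6000$. Suppose that $\pa_t+iA(t)$, $0\le t\le T$, has a unitary propagator $S(t,s)$. Suppose that for $\xi\in\mathcal C_1$ the left symbol of $A(t)$ is
\[ p-\tfrac i2\pa_x\cdot\pa_\xi p+q,\qquad p=\pm|\xi|+\sum_{\mu\les1}p_\mu,\quad q=\sum_{\mu\les1}q_\mu, \]
with $\mu$ dyadic and $p_\mu$ real. Assume that there are positive functions $\alpha_\mu(t,x)$ with
\begin{gather}
|\pa_x^\beta\alpha_\mu|+|\pa_x^\beta\pa_\xi^\gamma p_\mu|+\mu^{-2}|\pa_x^\beta\pa_\xi^\gamma q_\mu|\le C_{\beta\gamma}\mu^{|\beta|}\alpha_\mu\quad\text{for all }\beta,\gamma,\label{eq:H1}\\
\sum_\mu\big(\|\alpha_\mu\|_{L^\infty L^\infty}+\mu^{1/2}\|\alpha_\mu\|_{L^2E_\mu}\big)\le\ep,\label{eq:H2}
\end{gather}
and that all these functions are continuous in $t$. If $\ep$ is small, then for $m\in C_c^\infty(\mathcal C_0)$,
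\[ \|m(D)S(t,0)f\|_{L^2([0,T];E_1)}\le C\|f\|_{L^2}. \]
Neither $C$ nor the required size of $\ep$ depends on $T$.
\end{thm}

This contains the $L^2L^\infty$ Strichartz estimate, globally in time and without loss. The rays may have conjugate points, and we do not prove a dispersive estimate for $S(t,s)$. We construct an outgoing parametrix only along those rays which meet little curvature. In high dimension the other rays are so rare that we can afford to treat them on shorter time intervals. Outgoing parametrices for global Strichartz estimates were used by Metcalfe--Tataru \cite{MT}. Our Lipschitz bound on a large set of rays is similar in spirit to that of Crippa--De Lellis \cite{CDL}.

Theorem \ref{thm:LE} places $u$ in $L^2_t\dot C^{1/2}_x$, half a derivative short of what the usual energy estimate needs. To make up the difference, we use the fact that $\pa u$ oscillates along light rays. As in \cite{Ta99,St}, the small divisors due to nearly parallel waves are paid for by a gain from angular localization. We measure modulation with respect to the exact rough flow, in $V^2$ spaces (see \cite{HHK}). Normal forms were combined with Strichartz estimates at low regularity in \cite{AIT}.

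\subsection{The Einstein vacuum equations}
The stability theorems for Minkowski space assume smallness in weighted norms; see \cite{CK,LR} and, for borderline decay, \cite{Sh}. Klainerman \cite{Kl00} conjectured, for $n=3$, that a scale invariant smallness condition should imply completeness of the development. We prove the analogue in high dimension.

\begin{thm}\label{thm:E}
Let $n\ge6000$, and let $(\R^n,\bar g,\bar k)$ solve the vacuum constraint equations, with $\bar g_{ij}-\delta_{ij}$ and $\bar k_{ij}$ in $H^\infty$. There is $\ep_0=\ep_0(n)>0$ such that, if
\[ \|\bar g_{ij}-\delta_{ij}\|_{\dot B^{n/2}_{2,1}}+\|\bar k_{ij}\|_{\dot B^{n/2-1}_{2,1}}\le\ep_0, \]
then the maximal globally hyperbolic development is causally geodesically complete. It has global wave coordinates, in which the metric stays within $O(\ep_0)$ of the Minkowski metric.
\end{thm}

\subsubsection*{Plan of the paper}
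Section \ref{sec:2} collects elementary tools and proves Theorem \ref{thm:LE}. Section \ref{sec:3} proves Theorem \ref{thm:main}, and Section \ref{sec:4} proves Theorem \ref{thm:E}.

\section{Preliminaries}\label{sec:2}
\subsection{Notation and elementary estimates}
The letters $\la,\mu,\nu$ denote dyadic numbers. We take $P_\la=\varphi(D/\la)$, where $\varphi\ge0$ is radial and supported in $\frac12\le|\xi|\le2$, and $\sum P_\la=1$. We write
\[ f_\la=P_\la f,\qquad f^\la=\sum_{\mu\le\la}f_\mu,\qquad \tilde P_\la=\tilde\varphi(D/\la)=P_{\la/2}+P_\la+P_{2\la}. \]
A function \emph{has frequency $\la$} if its Fourier transform is supported in $|\xi|\sim\la$. It is \emph{smooth at scale $\ell$} if $|\pa^\gamma f|\les\ell^{-|\gamma|}$ for all $|\gamma|\ge0$. We abbreviate $\|\cdot\|_{L^p}$ to $\|\cdot\|_p$. Implicit constants may depend on $n$, but not on $T$ or $\ep$.

The following bounds are used throughout:
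\begin{gather}
\|f\|_{E_\la}\le\la^{n/2}\|f\|_2,\qquad \|f\|_{E_\la}\le(\la/\mu)^{n/2-\kappa}\|f\|_{E_\mu}\quad(\la\le\mu),\label{eq:E1}\\
\|m(D/\mu)f\|_\infty\les\|m\|_{H^\kappa}\|f\|_{E_\mu},\label{eq:E2}\\
\|fv\|_2\les\|f\|_{E_\la}\|v\|_2\quad\text{if $v$ has frequency $\la$}.\label{eq:E3}
\end{gather}
The first line follows from the definition and the second from the Cauchy--Schwarz inequality. For the third, sum over cubes $Q$ of side $1/\la$, using $\sum_Q\sup_Q|v|^2\les\la^n\|v\|_2^2$.

Given nonnegative functions $b_\mu(t)$ with $\sum_\mu\|b_\mu\|_{L^2(0,T)}\le\ep$, we set
\begin{equation}\label{eq:control}
b^2=\frac{\ep^2}{T}+\ep\sum_\mu\frac{b_\mu^2}{\|b_\mu\|_{L^2(0,T)}},\qquad\omega(I)=\|b\|_{L^2(I)},
\end{equation}
omitting terms with $b_\mu=0$. Then $\omega^2$ is additive, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:control2}
\sum_\mu b_\mu\le b,\qquad\sum_\mu\|b_\mu\|_{L^2(I)}\le\omega(I)\le2\ep .
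\end{equation}

\subsection{Schur multipliers}
Let $\fS$ be the set of functions $\rho(x,y)=\<\phi(x),\psi(y)\>$, where $\phi,\psi$ are bounded functions with values in a separable Hilbert space. Its norm is the infimum of $\|\phi\|_\infty\|\psi\|_\infty$. Taking tensor products shows that $\fS$ is a Banach algebra. We write $\rho\in\fS_\ell$ if $\|\pa_y^\gamma\rho\|_{\fS}\les\ell^{-|\gamma|}$ for all $\gamma$.

\begin{lem}\label{lem:Schur}
Let $f$ be smooth at scale $\ell$, let $j\ge1$, and put $z=x-y$. Let $\chi$ be smooth, supported in the unit ball and equal to $1$ near $0$. Then each of the functions
\[ f(x)-\sum_{|\gamma|<j}\pa^\gamma f(y)\frac{z^\gamma}{\gamma!},\qquad 1-\chi(z/\ell) \]
has the form $\sum_{|\gamma|=j}(z/\ell)^\gamma\rho_\gamma(x,y)$ with $\rho_\gamma\in\fS_\ell$.
\end{lem}

\begin{proof}
Take $\ell=1$. Bounded functions of $x$ alone or of $y$ alone lie in $\fS$. So does $k(z)$ when $\hat k\in L^1$, in particular when $k$ is a symbol of negative order. So does any function which is smooth at scale $1$ and supported in $|z|\les1$. To see this, expand it in Fourier series on unit cubes; for each Fourier mode the sum over the cubes is an inner product in $\ell^2$.

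The product of the first function with $\chi(z)$ is now handled by the integral form of Taylor's formula. For the remaining terms write
\[ 1-\chi(z)=\sum_{|\gamma|=j}z^\gamma\cdot\frac{j!}{\gamma!}\,\frac{z^\gamma(1-\chi(z))}{|z|^{2j}} . \]
The last factor is still a symbol of negative order after multiplication by a monomial of degree less than $j$.
\end{proof}

The next consequence is known from the theory of double operator integrals; see \cite{NP}.

\begin{coro}\label{cor:Lip}
Let $m=(m_0,\dots,m_n)$ be bounded real functions of $\xi$, let $f$ be smooth at scale $\ell$, and let $B$ be bounded on $L^2$. Then
\[ \|[f(m(D)),B]\|\les\ell^{-1}\max_j\|[m_j(D),B]\| . \]
\end{coro}

\begin{proof}
If $\rho(x,y)=\sum_i\phi_i(x)\psi_i(y)$, the map $B\mapsto\sum_i\phi_i(m(D))B\psi_i(m(D))$ has norm at most $\|\phi\|_\infty\|\psi\|_\infty$. On Hilbert--Schmidt operators it multiplies the kernel in Fourier variables by $\rho(m(\xi),m(\xi'))$. So Lemma \ref{lem:Schur} with $j=1$ expresses $[f(m(D)),B]$ through the commutators $[m_j(D),B]$. This identity extends to all $B$ by weak-$*$ continuity.
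\end{proof}

\subsection{Proof of Theorem \ref{thm:LE}}\label{sec:LE}
We take the plus sign, the other case being the same. Let $b_\mu(t)=\mu^{1/2}\|\alpha_\mu(t)\|_{E_\mu}$ and define $\omega$ by \eqref{eq:control}. By \eqref{eq:H1}, $\alpha_\mu$ is comparable to a constant on each cube $Q$ of side $1/\mu$. Hence, for $K\ge1$,
\begin{equation}\label{eq:sparse}
\|\alpha_\mu(t)\|_\infty\les\mu^{-1/2}b_\mu,\qquad\sum_Q\sup_Q\alpha_\mu^2\les K^{2\kappa}\mu^{-1}b_\mu^2,
\end{equation}
where the sum is over the lattice cubes which meet a given ball of radius $O(K/\mu)$. We put
\[ N=n/48,\qquad \|h\|_*=\|h\|_{W^{3,2N/(N-2)}} . \]

\smallskip
\emph{Step 1: good rays.} Fix $(s,y)$. For $t\ge s$ write $r=t-s$ and $K=1+\mu r$. For $\eta\in\mathcal C_0$ let $(x_t,\xi_t)$ solve $\dot x=\pa_\xi p$, $\dot\xi=-\pa_xp$, with value $(y,\eta)$ at time $s$. Define
\[ D_j(t,\eta)=\int_s^t\sum_\mu\mu\,(1+\mu(t'-s))^j\alpha_\mu(t',x_{t'})\,dt' . \]
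Fix a small constant $\delta$ and assume $\ep\le\delta$. We follow a ray only until $D_4$ reaches $\delta$, and from then on we freeze all the $D_j$. Until that time $|\xi_t-\eta|\les\delta$, so $\xi_t\in\mathcal C_1$. The good rays at time $t$ form the open set $\cG_t=\{\eta:D_4(t,\eta)<\delta\}$.

With $\Theta_t=(x_t-y)/r$, the ray equations are
\[ \xi_t=\eta-\int_s^t\sum_\mu\pa_xp_\mu\,dt',\qquad\Theta_t=\frac1r\int_s^t\Big(\frac{\xi_{t'}}{|\xi_{t'}|}+\sum_\mu\pa_\xi p_\mu\Big)dt' . \]
Derivatives of order $j$ in $(\Theta,\xi)$ of $\pa_xp_\mu$ and $\pa_\xi p_\mu$ are $O(\mu K^j\alpha_\mu)$ and $O(K^j\alpha_\mu)$ respectively. Separating the terms with $\mu(t'-s)\le1$ from the rest gives $r^{-1}\int_s^t\sum_\mu K^4\alpha_\mu\,dt'\les\ep+D_4$. We differentiate the equations in $\eta$ and absorb the small terms. This gives
\begin{equation}\label{eq:rays}
|\pa_\eta^\gamma(\xi_t-\eta)|+|\pa_\eta^\gamma(\Theta_t-\eta/|\eta|)|\les\delta\quad\text{on }\cG_t,\qquad|\gamma|\le4 .
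\end{equation}
The same argument applies to the difference of two good rays. Indeed, if $|F|+\mu^{-1}|\nabla F|\les\alpha_\mu$, then for all $x,x'$,
\[ |F(x)-F(x')|\les\mu|x-x'|\,(\alpha_\mu(x)+\alpha_\mu(x')). \]
So $\xi_t-\eta$ and $\Theta_t-\eta/|\eta|$ are $O(\delta)$-Lipschitz on the whole set $\cG_t$, which need not be connected. It follows that $\eta\mapsto\xi_t$ is a diffeomorphism of $\cG_t$ onto its image. Considering each sphere $|\eta|=\text{const}$ separately, we also get
\begin{equation}\label{eq:spread}
|\{\eta\in\cG_t:x_t\in B\}|\les(L/r)^{n-1}\quad\text{for every ball $B$ of radius $L$}.
\end{equation}

Good rays stay in $B(y,2r)$. By \eqref{eq:sparse} and \eqref{eq:spread},
\[ \int_{\cG_t}\alpha_\mu(t,x_t)^N\,d\eta\les K^{2\kappa-(n-1)}(\mu^{-1/2}b_\mu)^N\le(K^{-24}\mu^{-1/2}b_\mu)^N . \]
Minkowski's inequality, the Cauchy--Schwarz inequality and \eqref{eq:control2} now give
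\begin{equation}\label{eq:D7}
\|D_7(t,\cdot)\|_{L^N(\mathcal C_0)}\les\sum_\mu\int_s^t\mu^{1/2}K^{-17}b_\mu\,dt'\les\omega([s,t]).
\end{equation}

\smallskip
\emph{Step 2: a parametrix along good rays.} Let $h_0\in C_c^\infty(\cG_{t_1})$ and $s\le t\le t_1$. Use $\xi=\xi_t(\eta)$ as a coordinate on $\cG_t$, and set
\[ X(t,\xi)=x_t(\eta),\qquad h(t,\xi)=|\det\pa_\eta\xi_t|^{-1/2}h_0(\eta). \]
The method of characteristics gives a real phase $\Phi(t,\xi)$ with
\[ \nabla_\xi\Phi=X,\qquad \pa_t\Phi=p(t,X,\xi),\qquad \Phi(s,\xi)=y\cdot\xi. \]
Since $h$ is transported as a half density,
\[ \pa_th=\mathcal T_ph:=F\cdot\nabla_\xi h+\tfrac12(\operatorname{div}_\xi F)h,\qquad F(\xi)=(\pa_xp)(t,X(t,\xi),\xi). \]
By \eqref{eq:rays}, $\|h(t)\|_*\les\|h_0\|_*$ and $|\pa_\xi^\gamma X|\les r$ for $1\le|\gamma|\le4$. Define
\[ W[a](x)=\int e^{i(x\cdot\xi-\Phi(t,\xi))}a(x,\xi)\,d\xi,\qquad v=W[h]. \]
We claim that
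\begin{align}
\|(\pa_t+iA)v(t)\|_2&\les\sum_\mu\mu^{3/2}b_\mu(t)K^{-6/5}\|h_0\|_*,\label{eq:err}\\
\sup_{y'}\|\<x-y'\>^{-3}v(t)\|_2&\les\<r\>^{-6/5}\|h_0\|_* .\label{eq:decay}
\end{align}

We first record three estimates. Let $z=x-X$. Plancherel's theorem for Hilbert space valued functions gives $\|W[\rho(x,X)h]\|_2\les\|\rho\|_{\fS}\|h\|_2$. Integration by parts gives $W[z_ja]=iW[\pa_{\xi_j}a]$. For $\rho\in\fS_\ell$, a derivative falling on $\rho(x,X)h$ costs $K_\ell=1+r/\ell$, and one falling on $z$ costs $r$. Thus
\begin{equation}\label{eq:osc}
\|W[z^\gamma\rho(x,X)h]\|_2\les\|h\|_{H^3}\times
\begin{cases}K_\ell,&|\gamma|=1,\\ K_\ell^3+rK_\ell,&|\gamma|=3.\end{cases}
\end{equation}
Next, let $r^{1/2}\les L\le r$, and let $\psi$ be smooth at scale $L$ and equal to $1$ within distance $L$ of a set $Z$. For $x\in Z$ we may insert the factor $1-\chi(z/L)$ in $W[(1-\psi(X))h]$. Lemma \ref{lem:Schur} with $j=3$ and \eqref{eq:osc} then give
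\begin{equation}\label{eq:tail}
\|W[(1-\psi(X))h]\|_{L^2(Z)}\les(r/L^2)^2\|h\|_{H^3}.
\end{equation}
Finally, if $B(y,2r)\cap\operatorname{supp}\psi$ is covered by $J$ balls of radius $L$, then \eqref{eq:spread} and H\"older's inequality give
\begin{equation}\label{eq:few}
\|\psi(X)h\|_{H^3}\les(r/L)^3\big(J(L/r)^{n-1}\big)^{1/N}\|h\|_* .
\end{equation}

To prove \eqref{eq:decay} we may assume $r\ge1$. Take $L=r^{4/5}$ and $Z=B(y',L)$. Outside $Z$ the weight is at most $L^{-3}$. Inside $Z$ we apply \eqref{eq:tail} and \eqref{eq:few} with $J\les1$.

To prove \eqref{eq:err}, write $(\pa_t+iA)v=\sum_\mu\mathcal R(p_\mu,q_\mu)h$, where
\[ \mathcal R(p,q)h=W\Big[\mathcal T_ph+i\big(p(x,\xi)-p(X,\xi)\big)h+\big(\tfrac12\pa_x\cdot\pa_\xi p+iq\big)(x,\xi)h\Big]. \]
Here $X$ and $\Phi$ are fixed, so $\mathcal R$ is linear in $(p,q)$. If $(p,q)$ obeys \eqref{eq:H1} with $\alpha_\mu$ replaced by a constant $\bar\alpha$, then for any amplitude $h$,
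\begin{equation}\label{eq:crude}
\|\mathcal R(p,q)h\|_2\les\bar\alpha\mu^2K^3\|h\|_{H^3}.
\end{equation}
To see this, use Fourier series in $\xi$ to reduce to symbols which are products of a function of $x$ and a function of $\xi$. Expand $p$ about $x=X$ to second order, and $\pa_x\cdot\pa_\xi p$ to order zero. Put $p_{jk}=\pa_{x_j}\pa_{x_k}p(X,\xi)$. Integration by parts replaces
\[ iz\cdot Fh\ \text{ by }\ -\operatorname{div}_\xi(Fh),\qquad \tfrac i2z_jz_kp_{jk}h\ \text{ by }\ \tfrac12p_{jk}\pa_{\xi_j}X_k\,h-\tfrac i2\pa_{\xi_j}\pa_{\xi_k}(p_{jk}h). \]
Since $\operatorname{div}_\xi F=(\pa_x\cdot\pa_\xi p)(X,\xi)+p_{jk}\pa_{\xi_j}X_k$, all the explicit terms cancel except the last, which contributes $\bar\alpha\mu^2K^2$. By Lemma \ref{lem:Schur} and \eqref{eq:osc}, the two Taylor remainders contribute $\bar\alpha\mu^3(K^3+rK)$ and $\bar\alpha\mu^2K$. The term $q$ contributes $\bar\alpha\mu^2$. As $\mu\les1$, this proves \eqref{eq:crude}.

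When $K\le2$, \eqref{eq:crude} is enough. When $K>2$, put $\bar\alpha=\mu^{-1/2}b_\mu$ and $L=rK^{-1/5}\gtrsim1/\mu$. Let $Z_0$ be the union of $\{\alpha_\mu>K^{-9/2}\bar\alpha\}$ and the exterior of $B(y,6r)$. By \eqref{eq:sparse}, $Z_0\cap B(y,6r)$ is covered by $J\les K^{2\kappa+9}$ cubes of side $1/\mu$. Since $n\ge6000$, we have $J(L/r)^{n-1}\les K^{-n/10}$.

Choose $\psi_0$ and $\psi$, smooth at scale $L$, as follows. The function $\psi_0$ equals $1$ on $Z_0$ and is supported within $L$ of it. The function $\psi$ equals $1$ within $2L$ of $Z_0$ and is supported within $3L$ of it. Split $\mathcal R(p_\mu,q_\mu)h$ into
\[ \mathcal R\big((1-\psi_0)(p_\mu,q_\mu)\big)h+\mathcal R\big(\psi_0(p_\mu,q_\mu)\big)\big(\psi(X)h\big)+\mathcal R\big(\psi_0(p_\mu,q_\mu)\big)\big((1-\psi(X))h\big). \]
We measure the three terms in units of $\bar\alpha\mu^2\|h\|_*$. The first is $O(K^{3-9/2})$ by \eqref{eq:crude}. The second is $O(K^{3+3/5-24/5})$ by \eqref{eq:crude} and \eqref{eq:few}. In the third, all the coefficients evaluated at $X$ vanish, and the others are supported in $Z=\operatorname{supp}\psi_0$. Separating variables and using \eqref{eq:tail}, with $r/L^2\sim\mu K^{-3/5}$, we find that it is $O(K^{-6/5})$. This proves \eqref{eq:err}.

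\smallskip
\emph{Step 3: sources which emit good rays.} Let $I=[t_0,t_1]$. For each $s\in I$ take a point $y_s$ and an amplitude $h_s$ supported in the set $\cG_{t_1}$ associated with $(s,y_s)$. Put
\[ \phi_s=\int e^{i(x-y_s)\cdot\eta}h_s(\eta)\,d\eta,\quad H^2=\int_I\|h_s\|_*^2\,ds,\quad \mathcal S=\sup_{t\in I}\Big\|\int_t^{t_1}S(0,s)\phi_s\,ds\Big\|_2 . \]
We show that
\begin{equation}\label{eq:good}
\mathcal S\les H .
\end{equation}
Let $v_s$ be the parametrix of Step 2 with $v_s(s)=\phi_s$, and let $e_s=(\pa_t+iA)v_s$. Expanding the square in the definition of $\mathcal S$ leads to the products $\<S(s',s)\phi_s,\phi_{s'}\>$ with $s<s'$. Substitute
\[ S(s',s)\phi_s=v_s(s')-\int_s^{s'}S(s',\tau)e_s(\tau)\,d\tau, \]
and integrate the second term in $s'$ first. The result is
\[ \mathcal S^2\le2\iint_{s<s'}|\<v_s(s'),\phi_{s'}\>|\,ds\,ds'+2\mathcal S\iint_{s<\tau}\|e_s(\tau)\|_2\,ds\,d\tau . \]
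Since $\|\<x-y_{s'}\>^3\phi_{s'}\|_2\les\|h_{s'}\|_*$, the first integral is $O(H^2)$ by \eqref{eq:decay}. By \eqref{eq:err} and Young's inequality, the second is $O(\sum_{\mu\les1}\mu^{1/2}\|b_\mu\|_2H)=O(H)$. This gives \eqref{eq:good}.

\smallskip
\emph{Step 4: general sources.} Let $R\ge1$, and let $f_s$ be supported in $B(y_s,R)$, with $y_s$ measurable. By duality and a dyadic decomposition of the weight, it suffices to prove
\begin{equation}\label{eq:dual}
\Big\|\int_0^TS(0,s)m(D)f_s\,ds\Big\|_2\les R^{\kappa-1}\|f\|_{L^2L^2}.
\end{equation}
For $j\ge0$, divide $[0,T]$ into $4^j$ intervals with equal values of $\omega$, so that $\omega\les2^{-j}$ on each. Let $t_j(s)$ be the right endpoint of the interval containing $s$. Fix a smooth function $\chi_*$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. For the source $(s,y_s)$ set
\[ \chi_j(\eta)=\chi_*\big(D_4(t_j(s),\eta)/\delta\big),\qquad\chi_{-1}=0 . \]
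Then $\chi_j\to1$ as $j\to\infty$, because $t_j(s)\to s$. So $m(D)f_s$ is, up to a constant factor, the sum of the sources with amplitudes
\[ h_{s,j}=(\chi_j-\chi_{j-1})\,m(\eta)\,e^{iy_s\cdot\eta}\hat f_s(\eta), \]
and $h_{s,j}$ is supported in $\cG_{t_j(s)}$.

By \eqref{eq:rays}, the derivatives of $\chi_j$ of order at most $3$ are $O((1+D_7)^3)$, which is bounded in $L^{N/3}$ by \eqref{eq:D7}. For $j\ge1$, on the support of $h_{s,j}$ we have $D_4(t_{j-1}(s),\eta)\ge\delta/2$. So, by \eqref{eq:D7} again, the indicator function of this support has $L^{N/2}$ norm $O(4^{-j})$. By the Hausdorff--Young and H\"older inequalities, the derivatives of $e^{iy_s\cdot\eta}\hat f_s$ of order at most $3$ are $O(R^{3+6n/N}\|f_s\|_2)$ in $L^\ell$, where $\frac1\ell=\frac12-\frac6N$. Since $3+6n/N=\kappa-1$, H\"older's inequality gives
\[ \|h_{s,j}\|_*\les4^{-j}R^{\kappa-1}\|f_s\|_2 . \]
Apply \eqref{eq:good} on each of the $4^j$ intervals. Summing over them by the Cauchy--Schwarz inequality costs a factor $2^j$. The sum over $j$ therefore converges, and \eqref{eq:dual} follows. \qed

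\section{Global well-posedness}\label{sec:3}
We use the classical local theory \cite[Chapter 6]{Ho}. For $H^\infty$ data with $\|u_0\|_\infty$ small there is a unique local $H^\infty$ solution. It depends smoothly on parameters, and it continues as long as $u$ remains small and $\pa u$ remains bounded. By time reversal it is enough to consider $t\ge0$.

\subsection{The bootstrap assumption}
After division by $-g^{00}$ and a change of notation, the equation reads
\[ \pa_t^2u=2g^j(u)\pa_j\pa_tu+g^{jk}(u)\pa_j\pa_ku+Q. \]
For $U=(|D|u,\pa_tu)$ this becomes
\[ \cP U=(0,Q),\qquad\cP=\pa_t+iM(u,D). \]
The $2\times2$ matrix $M(u,\xi)$ is a finite sum of products of a function of $u$ and a function of $\xi$ homogeneous of degree one. Its eigenvalues are
\[ a_\pm(u,\xi)=-g^j\xi_j\pm|\xi|_u,\qquad|\xi|_u^2=(g^{jk}+g^jg^k)\xi_j\xi_k . \]
For small $u$ there is a smooth matrix $\Sigma(u,\xi)$, homogeneous of degree zero, with $\Sigma M\Sigma^{-1}=\operatorname{diag}(a_+,a_-)$. From now on $c$ denotes a generic smooth function of $u$, and $m$ a generic element of $C_c^\infty(\R^n\setminus\{0\})$.

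Let $u$ be a nonzero $H^\infty$ solution on $[0,T]$. Put
\[ b_\mu(t)=\sum_\nu\min(\mu/\nu,\nu/\mu)^{1/2}\,\nu^{-1/2}\|U_\nu(t)\|_{E_\nu}. \]
We assume that, for a small constant $\ep$,
\begin{equation}\label{eq:boot}
\sum_\mu\big(\mu^{n/2-1}\|U_\mu\|_{L^\infty L^2}+\|b_\mu\|_{L^2(0,T)}\big)\le\ep,
\end{equation}
and we define $b$ and $\omega$ by \eqref{eq:control}. The assumption is invariant under dyadic scaling. It implies $\|u\|_\infty\les\ep$ and, at each time,
\begin{equation}\label{eq:holder}
|u(x)-u(x')|\les b|x-x'|^{1/2},\qquad\la\|u-u^\la\|_\infty+\|\pa u^\la\|_\infty\les\min(\la^{1/2}b,\la\ep).
\end{equation}
The telescoping sum $c(u)=c(0)+\sum_\nu(c(u^\nu)-c(u^{\nu/2}))$ gives Moser's estimate in the form
\begin{equation}\label{eq:moser}
\la\|P_\la c(u)\|_2\les\sum_\nu\min(1,\nu/\la)^{2n}\|U_\nu\|_2 .
\end{equation}
In particular $\|P_\la c(u)\|_{E_\la}\les\ep$.

Consider $\cP U_\la=P_\la(0,Q)-i[P_\la,M(u,D)]U$. Decompose $U$ in the commutator, and one factor $\pa u$ in $Q$, into pieces of frequency $\nu$. When $\nu\ll\la$, the remaining factor may be localized to frequency $\la$, and $\nabla c(u)=c'(u)\nabla u$. So $\cP U_\la$ is a sum, with bounded coefficients, of the terms
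\begin{align}
&P_\la\big(v\cdot m(D/\nu)U_\nu\big),\quad v=m'(D/\la)(c(u)\pa u),&&\nu\ll\la,\label{eq:lo}\\
&P_\la\big(c(u)\pa u\cdot m(D/\nu)U_\nu\big),\quad\nu[P_\la,c(u)]m(D/\nu)U_\nu,&&\nu\gtrsim\la.\label{eq:hi}
\end{align}

\begin{lem}\label{lem:coef}
At each time,
\begin{align}
\mu\|P_\mu c(u)\|_{E_\mu}+\|P_\mu(c(u)\pa u)\|_{E_\mu}&\les\mu^{1/2}b_\mu,\label{eq:c1}\\
\|P_\mu(c(u)\pa u\,\pa u)\|_{E_\mu}+\|\cP U_\mu\|_{E_\mu}&\les\mu\,b\,b_\mu.\label{eq:c2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:E1}, $\|U_\nu\|_{E_\mu}\les(\mu/\nu)^{10}\mu^{1/2}b_\mu$ when $\nu\gtrsim\mu$. This bounds $P_\mu(c(u)\pa u_\nu)$ for such $\nu$. For $\nu\ll\mu$ we localize $c(u)$ to frequency $\mu$ and use $\sum_{\nu\le\mu}\|\pa u_\nu\|_\infty\les\mu^{1/2}b_\mu$. This bounds the second term of \eqref{eq:c1}, and the first follows by taking a gradient.

For \eqref{eq:c2}, take $\la=\mu$ above. By \eqref{eq:c1}, the term \eqref{eq:lo} is $O(\mu^{1/2}b_\mu\nu^{1/2}b_\nu)$ in $E_\mu$. In the first term of \eqref{eq:hi} only the frequencies $\les\nu$ of $c(u)\pa u$ contribute, so it is $O(\nu^{1/2}b\|U_\nu\|_{E_\mu})$. The commutator is $O(\nu\mu^{-1/2}b\|U_\nu\|_{E_\mu})$ by \eqref{eq:holder}. Now sum in $\nu$.
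\end{proof}

Define the symmetric half-wave operators
\[ A_\pm(t)=\operatorname{Re}\sum_\la\tilde P_\la\,a_\pm(u^\la,D)P_\la,\qquad\operatorname{Re}B=\tfrac12(B+B^*). \]
Since $u$ is smooth, $L_\pm=\pa_t+iA_\pm$ has a unitary propagator $S_\pm(t,s)$. The operators $A_\pm$ change frequencies by a bounded factor at most. By \eqref{eq:holder}, their left symbols $\sigma_\pm$ satisfy
\begin{equation}\label{eq:A1}
|\pa_\xi^\gamma(\sigma_\pm(t,x,\xi)-a_\pm(u(t,x),\xi))|\les b(t)|\xi|^{1/2-|\gamma|}.
\end{equation}
The usual kernel bounds for commutators and almost orthogonality give, for $f$ of frequency $\mu$,
\begin{equation}\label{eq:A2}
\|[A_\pm,f]\|\les\mu\|f\|_\infty,\qquad\|[A_\pm,m(D/\la)]\|\les\min(\la^{1/2}b,\|\nabla u\|_\infty).
\end{equation}

Theorem \ref{thm:LE} applies to $A_\pm$, with
\[ p=\sum_\la\varphi(\xi/\la)a_\pm(u^\la,\xi),\qquad\alpha_\mu=|u_\mu|*\mu^n\<\mu\,\cdot\>^{-2n}. \]
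Indeed, $a_\pm(u^\la,\xi)\mp|\xi|$ is the sum over $\mu\le\la$ of the differences $a_\pm(u^\mu,\xi)-a_\pm(u^{\mu/2},\xi)$, and these obey the bounds for $p_\mu$. Expand the composition with $\tilde P_\la$, and the adjoint, to first order. Since $\nabla\tilde\varphi=0$ on the support of $\varphi$, the only first order term is $-\frac i2\pa_x\cdot\pa_\xi p$. The remainders contain two derivatives in $x$ and obey the bounds for $q_\mu$. Finally, \eqref{eq:boot} gives \eqref{eq:H2} with $C\ep$ in place of $\ep$. After rescaling we obtain
\begin{equation}\label{eq:LE}
\|m(D/\la)S_\pm(t,0)f\|_{L^2E_\la}\les\la^{(n-1)/2}\|f\|_2 .
\end{equation}

\subsection{Function spaces}
For a function $v$ on an interval $I\subset[0,T]$, possibly with values in $\ell^2$, let
\[ \|v\|_{V_\pm}^2=\sup_t\|v(t)\|_2^2+\sup_{t_0<t_1<\cdots}\sum_i\|v(t_{i+1})-S_\pm(t_{i+1},t_i)v(t_i)\|_2^2 . \]
Extend $S_\pm(0,t)v(t)$ by constants outside $I$. Its increments over a time $\tau$ are $O(|\tau|^{1/2}\|v\|_{V_\pm})$ in $L^2L^2$. Mollifying it at time scale $1/d$ and applying $S_\pm(t,0)$, we obtain a function $v^{(d)}$ with
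\begin{equation}\label{eq:mod}
d^{1/2}\|v-v^{(d)}\|_{L^2L^2}+d^{-1/2}\|L_\pm v^{(d)}\|_{L^2L^2}+\|v^{(d)}\|_{L^\infty L^2}\les\|v\|_{V_\pm}.
\end{equation}
We also use the norms
\[ \|v\|_{Y_\la}=\inf_{v=v_++v_-+v_0}\big(\|v_+\|_{V_+}+\|v_-\|_{V_-}+\la^{1/2}\|v_0\|_{L^2L^2}+\|v_0\|_{L^\infty L^2}\big). \]

The following quantity measures how far the flow can move frequencies. Put $m_0=\tilde\varphi$ and $m_j=\xi_j\tilde\varphi$ for $1\le j\le n$. Let $\Gamma(\tau)$ be the least constant such that
\[ \|[m_j(D/\la),S_\pm(t,s)]\|\le\Gamma(\tau)\,\omega([s,t])\quad\text{for all $j$, $\la$ and $0\le t-s\le\tau$}. \]
Clearly $\Gamma(2\tau)\le2\Gamma(\tau)$. By \eqref{eq:A2} and the bound $b\ge\ep T^{-1/2}$, we have $\Gamma(\tau)\to0$ as $\tau\to0$. We call $I$ \emph{admissible} if $\ep\Gamma(|I|)\le1$. Lemma \ref{lem:adm} will show that every interval is admissible.

\begin{lem}\label{lem:mult}
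Let $I$ be admissible.
\begin{enumerate}
\item[(a)] Let $(\psi_e)$ be a family of symbols supported in $|\xi|\sim1$, smooth at scale $\theta\le1$, whose supports have bounded overlap. Then $v\mapsto(\psi_e(D/\la)v)_e$ maps $V_\pm$ to $\ell^2$ valued $V_\pm$ with norm $O(\theta^{-1})$.
\item[(b)] If $(c_e)$ is a bounded family of smooth functions, then $(v_e)\mapsto(c_e(u)v_e)$ is bounded on $\ell^2$ valued $V_\pm$.
\end{enumerate}
In particular $m(D/\la)$, $c(u)$ and $c(u^\la)$ are bounded on $Y_\la$.
\end{lem}

\begin{proof}
Since $\omega^2$ is additive, it suffices to show that these operators commute with $S_\pm(t,s)$ up to errors of norm $O(\theta^{-1}\ep^{-1}\omega(J))$ and $O(\omega(J))$ respectively, where $J=[s,t]\subset I$.

(a) Averaging over random signs reduces this to a single symbol $\psi=\sum\pm\psi_e$. After a finite dyadic decomposition we may assume that $\psi$ is supported in $\operatorname{supp}\varphi$. Then $\psi=f(m_0,\dots,m_n)$ with $f(y_0,y')=\rho(y_0)\psi(y'/y_0)$, where $\rho$ is a bump function supported near $1$ and $\rho(1)=1$. Now apply Corollary \ref{cor:Lip}.

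(b) Let $f=P_\mu c_e(u)$. By \eqref{eq:c1}, $\mu\|f\|_\infty+\|\pa_tf\|_\infty\les\mu^{1/2}b_\mu$. If $\mu|J|\le1$, then \eqref{eq:A2} gives
\[ \|f(t)S_\pm(t,s)-S_\pm(t,s)f(s)\|\les\int_J\mu^{1/2}b_\mu\le\|b_\mu\|_{L^2(J)}. \]
If $\mu|J|>1$, the same bound holds, since the Sobolev inequality in time gives $\sup_J\|f\|_\infty\les\|b_\mu\|_{L^2(J)}$. Sum in $\mu$ using \eqref{eq:control2}.

For the last assertion, note that by \eqref{eq:holder} the function $(c(u)-c(u^\la))v$ may be placed in the component $v_0$.
\end{proof}

\subsection{The trilinear estimate}
The next proposition replaces the bound $\pa u\in L^1L^\infty$.

\begin{prop}\label{prop:tri}
Let $I$ be admissible and let $f$ be a component of $m(D/\mu)U_\mu$. Let $v$ and $w$ have frequencies $\la$ and $\nu$. Then
\[ \Big|\int_I\<c(u)fv,w\>\,dt\Big|\les\min(\la/\nu,\nu/\la)^5\,\|b_\mu\|_{L^2(I)}\|v\|_{Y_\la}\|w\|_{Y_\nu}. \]
\end{prop}

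\begin{proof}
By complex conjugation we may assume $\la\le\nu$. Normalize $v$ and $w$ to have norm $1$.

\smallskip
\emph{Step 1: reductions.} If $\mu\gg\nu$, or if $\nu\gg\max(\mu,\la)$, we may localize $c(u)$ to frequency $\max(\mu,\nu)$. We use \eqref{eq:E3}, placing $f$ in $E_\la$ in the first case and the localized $c(u)$ in $E_\la$ in the second. By \eqref{eq:E1} and \eqref{eq:c1}, the integrand is then $O((\la/\nu)^{10}b\,b_\mu)$.

So assume $\nu\sim\max(\mu,\la)$. For a function $F$ write
\[ [F]=\|F\|_\infty\ \text{ if }\mu\ll\la,\qquad[F]=\min(\|F\|_\infty,\|F\|_{E_\la})\ \text{ otherwise}. \]
Multiplication by $F$ has norm $O([F])$ on functions of frequency $\la$, and $[f]\les(\la/\nu)^{10}\mu^{1/2}b_\mu$. We may therefore discard any part of $v$ or $w$ which is $O(\la^{-1/2})$ in $L^2L^2$. This disposes of $v_0$ and $w_0$. By \eqref{eq:holder}, it also disposes of the part of $\bar c(u)w$ away from frequency $\nu$. In view of Lemma \ref{lem:mult}, we may now assume that $c=1$, $v\in V_{\iota}$ and $w\in V_{\iota'}$ for some signs $\iota,\iota'$.

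We may also insert the cutoff $\zeta(t)=\min(1,\mu\operatorname{dist}(t,\pa I))$, because $\|1-\zeta\|_{L^2(I)}\les\mu^{-1/2}$. Set
\[ (d,d')=(\mu,\mu)\ \text{ if $\mu\ll\la$ and $\iota=\iota'$},\qquad(d,d')=(\nu,\la)\ \text{ otherwise}. \]

\smallskip
\emph{Step 2: integration by parts in time.} For a $\mathbb C^2$ valued function $F$ of frequency $\mu$, let
\[ \mathcal B(F,v)=(M(u,D)F)\,v+F\,a_\iota(u,D)v-a_{\iota'}(u,D)(Fv). \]
If $k$ and $\xi$ denote the frequencies of $F$ and $v$, this operator has the matrix symbol
\[ \Omega(u;k,\xi)=M(u,k)+a_\iota(u,\xi)-a_{\iota'}(u,k+\xi). \]
Suppose that for some $\beta\in L^2(I)$,
\begin{equation}\label{eq:F}
[F]+\mu^{-1}[M(u,D)F]\les\mu^{1/2}\beta,\qquad[\cP F]\les\mu\,b\,\beta .
\end{equation}
We claim that, for $v$ of frequency $\la$ and arbitrary $w$,
\begin{equation}\label{eq:basic}
\Big|\int_I\zeta\,\<\mathcal B(F,v),w\>\,dt\Big|\les(d\mu)^{1/2}\|\beta\|_2\|v\|_{V_\iota}\|w\|_{V_{\iota'}} .
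\end{equation}

Consider the operator $\mathcal Z=\pa_t(\zeta F)+i\zeta(A_{\iota'}F-FA_\iota)$. By \eqref{eq:A1},
\[ \mathcal Zv=-i\zeta\mathcal B(F,v)+(\zeta'F+\zeta\cP F)v+O_{L^2}\big(d^{1/2}b\,[F]\,\|v\|_2\big). \]
When $\mu\ll\la$ and $\iota=\iota'$, we have used here that the error involves only the difference of $\sigma_\iota-a_\iota$ at $\xi+k$ and at $\xi$. That difference is a bilinear symbol of size $\mu\la^{-1/2}b$. Since $\|\zeta'\|_2\les\mu^{1/2}$, all the terms after the first are acceptable in $L^1L^2$. It remains to bound $\int_I\<\mathcal Zv,w\>dt$.

Put $w'=w^{(d)}$. If $\mu\ll\la$ and $\iota=\iota'$, put $v'=v^{(d)}$. In this case $\|\mathcal Z\|\les d\mu^{1/2}\beta+\mu b\beta$ on all of $L^2$, by \eqref{eq:A2}. In the other cases this bound holds on functions of frequency $\la$. We then put $v'=m'(D/\la)v^{(d)}$, where $m'(D/\la)v=v$; by \eqref{eq:A2}, $v'$ still satisfies \eqref{eq:mod}. In all cases \eqref{eq:mod} allows us to replace $(v,w)$ by $(v',w')$. Integrating $\frac d{dt}\<\zeta Fv',w'\>$ over $I$ gives
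\[ \int_I\<\mathcal Zv',w'\>\,dt=-\int_I\big(\<\zeta FL_\iota v',w'\>+\<\zeta Fv',L_{\iota'}w'\>\big)dt, \]
and \eqref{eq:basic} follows from \eqref{eq:mod}.

The same proof bounds a sum over families $(F_e,v_e,w_e)$, provided \eqref{eq:F} holds uniformly in $e$ and we use the $\ell^2$ valued norms of $(v_e)$ and $(w_e)$.

\smallskip
\emph{Step 3: division by $\Omega$.} For $k$ and $\xi$ not parallel, take a Whitney partition of unity $1=\sum_{\theta}\sum_e\chi_{\theta,e}(k,\xi)$. Here $\theta\les1$ is dyadic and $e$ runs over a $\theta$-separated set of unit vectors. On the support of $\chi_{\theta,e}$, both $k$ and $\xi$ lie within angle $O(\theta)$ of $\pm e$, and $|k\wedge\xi|\sim\theta|k||\xi|$. We include in $\chi_{\theta,e}$ harmless cutoffs to $|k|\sim\mu$, $|\xi|\sim\la$ and $|k+\xi|\sim\nu$. Then $k+\xi$ also lies within angle $O(\theta)$ of $\pm e$. So in this piece we may replace $w$ by a smooth projection $\Pi_ew$ to such a double sector.

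The eigenvalues of $\Omega$ are $\pm|k|_u+\iota|\xi|_u-\iota'|k+\xi|_u$. By Heron's formula, the product of the four numbers $|k|_u\pm|\xi|_u\pm|k+\xi|_u$ equals $-4|k\wedge\xi|_u^2$. Two of them are symbols of size $\min(\mu,\la)$, and the other two are symbols of size $\nu$. Hence $\min(\mu,\la)\theta^2\Omega^{-1}$ has bounded derivatives of all orders in $u$ and in the rescaled variables
\[ k^\parallel/\mu,\quad k^\perp/(\mu\theta),\quad\xi^\parallel/\la,\quad\xi^\perp/(\la\theta), \]
where the components are taken relative to $e$. If $\mu\ll\la$ and $\iota\ne\iota'$, the same is true of $\la\Omega^{-1}$. Regard $m$ as a row vector and expand in Fourier series in the rescaled variables:
\[ m(k/\mu)\chi_{\theta,e}(k,\xi)=\frac1{d'\theta^2}\sum_lc_{e,l}(u)\,\Omega(u;k,\xi)\,\phi_{e,l}(k/\mu)\,\psi_{e,l}(\xi/\la). \]
The row vectors $c_{e,l}$ and their derivatives decay rapidly in $l$, uniformly in $\theta$ and $e$. The functions $\phi_{e,l}$ and $\psi_{e,l}$ are supported in the double sector and are smooth at scale $\theta$, with bounds of polynomial growth in $l$. So it suffices to consider a single $l$, which we drop from the notation.

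We apply \eqref{eq:basic} to
\[ F_e=\phi_e(D/\mu)U_\mu,\qquad v_e=\psi_e(D/\la)v,\qquad w_e=c_e(u)^*\Pi_ew . \]
By Lemma \ref{lem:mult}, $(v_e)$ and $(w_e)$ have norm $O(\theta^{-1})$. To check \eqref{eq:F}, write
\[ \cP F_e=\phi_e(D/\mu)\cP U_\mu+i[M(u,D),\phi_e(D/\mu)]U_\mu . \]
We estimate the commutator through its kernel, using \eqref{eq:holder}, and the first term by \eqref{eq:c2}. Since $\|\phi_e\|_{H^{\kappa+1}}\les\theta^{(n-1)/2-\kappa-1}$, the argument for \eqref{eq:E2} gives the $L^\infty$ version of \eqref{eq:F} with $\beta=\theta^{21}b_\mu$. The kernel of $\phi_e(D/\mu)$ is bounded in $L^1$ and lives at distances $O(1/(\mu\theta))$. So for $\mu\gtrsim\la$, \eqref{eq:E1} gives the $E_\la$ version with $\beta=\theta^{-1}(\la/\nu)^{20}b_\mu$. Taking a geometric mean, we obtain \eqref{eq:F} in all cases with $\beta=\theta^{10}(\la/\nu)^{10}b_\mu$.

The pieces with angle $\theta$ therefore contribute at most a constant times
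\[ \frac{(d\mu)^{1/2}}{d'}\,\theta^6(\la/\nu)^{10}\|b_\mu\|_{L^2(I)}\les\theta^6(\la/\nu)^9\|b_\mu\|_{L^2(I)} . \]
Summing in $\theta$ completes the proof.
\end{proof}

\begin{coro}\label{cor:tri}
Let $I$ be admissible, and let $v$ and $w$ have frequencies $\nu$ and $\la$. If $B=c(u)\pa u$ or $B=\nu[m(D/\la),c(u)]$, then
\[ \Big|\int_I\<Bv,w\>\,dt\Big|\les\min(\la/\nu,\nu/\la)^3\,\omega(I)\|v\|_{Y_\nu}\|w\|_{Y_\la}. \]
\end{coro}

\begin{proof}
For the first operator, sum Proposition \ref{prop:tri} in $\mu$; this even gives the exponent $5$. For the second, let $\tau_z$ denote translation by $z$ and write
\[ [c(u),m(D/\la)]=\int_{\R^n}\int_0^1\la^n\check m(\la z)\,\tau_{\sigma z}\,\big(z\cdot\nabla c(u)\big)\,\tau_{(1-\sigma)z}\,d\sigma\,dz . \]
By Lemma \ref{lem:mult}(a), $\tau_z$ has norm $O(\<\nu z\>)$ on functions of frequency $\nu$ in $Y_\nu$. So we lose a factor of at most $(1+\nu/\la)^2$.
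\end{proof}

\subsection{The linear estimate}
Let $I$ be admissible. Denote by $\cN_\la$ the class of operators $B(t)$ such that
\[ \|B(t)\|\les\la^{1/2}b(t),\qquad\Big|\int_I\<Bv,w\>\,dt\Big|\les\omega(I)\|v\|_{Y_\la}\|w\|_{Y_\la} \]
for all $v,w$ of frequency $\la$. Terms of norm $O(b^2)$ satisfy the second bound trivially.

This class is preserved by adjoints, and by composition with $m(D/\la)$ or $c(u^\la)$. This follows from Lemma \ref{lem:mult}, together with the fact that the part of $c(u^\la)v$ away from frequency $\la$ is $O(\la^{-1/2}b\|v\|_2)$. For $\la'\sim\la$, the class contains
\[ \la[m(D/\la),c(u)],\qquad c(u^\la)\pa u^\la,\qquad\la\big(c(u)-c(u^{\la'})\big). \]
The first is covered by Corollary \ref{cor:tri}. Up to $O(b^2)$, the other two are $\sum_{\mu\le\la}c(u)\pa u_\mu$ and $\sum_{\mu>\la'}\la c'(u)u_\mu$, to which Proposition \ref{prop:tri} applies.

For a smooth symbol $p(u,\xi)$ with compact support in $\xi\ne0$, put $\Op(p)=p(u^\la,D/\la)$. Such a symbol is a rapidly convergent sum of products $c(u)m(\xi)$. We thus obtain the following calculus, modulo $\cN_\la$:
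\begin{equation}\label{eq:calc}
\begin{gathered}
\la\Op(p)\Op(p')\equiv\la\Op(pp'),\qquad\la\Op(p)^*\equiv\la\Op(p^*),\\
\la p(u,D/\la)\equiv\la\Op(p),\qquad[\pa_t,\Op(p)]\equiv0,\\
A_\pm m(D/\la)\equiv m(D/\la)A_\pm\equiv\la\Op(a_\pm m).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:adm}
If $\ep$ is small, every interval in $[0,T]$ is admissible.
\end{lem}

\begin{proof}
Suppose that $\ep\Gamma(\tau)\le1$. By \eqref{eq:calc}, $[A_\pm,m_j(D/\la)]\in\cN_\la$ on all intervals of length at most $\tau$. Test this on two solutions of $L_\pm v=0$, projected to frequency $\la$. Since
\[ \frac d{dt}S_\pm(s,t)m_j(D/\la)S_\pm(t,s)=iS_\pm(s,t)[A_\pm,m_j(D/\la)]S_\pm(t,s), \]
we get $\Gamma(\tau)\le C_0$, with $C_0$ independent of $\ep$, $\tau$ and $T$. If $2C_0\ep\le1$, it follows that $\ep\Gamma(2\tau)\le1$. The assumption holds for small $\tau$, and so it holds for all $\tau$.
\end{proof}

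\begin{prop}\label{prop:lin}
Let $Z\in C^1([0,T];H^\infty)$. Suppose that
\begin{equation}\label{eq:force}
\Big|\int_I\<\cP Z_\la,w\>\,dt\Big|\les\omega(I)\,d_\la\|w\|_{Y_\la}
\end{equation}
for every interval $I$ and every $w$ of frequency $\la$. Then on $[0,T]$,
\[ \|Z_\la\|_{Y_\la}+\la^{-(n-1)/2}\|Z_\la\|_{L^2E_\la}\les\|Z_\la(0)\|_2+\ep d_\la . \]
\end{prop}

\begin{proof}
Put $v=\tilde P_\la\Op(\Sigma\tilde\varphi)Z_\la$, $L=\operatorname{diag}(L_+,L_-)$ and $V=V_+\times V_-$. Then
\[ Z_\la=\tilde P_\la\Op(\Sigma^{-1}\tilde\varphi)v+RZ_\la, \]
where the kernel of $R$ is $O(\min(\ep,\la^{-1/2}b)\la^n\<\la(x-y)\>^{-2n})$. Absorbing $RZ_\la$, we get $\|Z_\la\|_{Y_\la}\les\|v\|_V$ and $\|Z_\la\|_{E_\la}\les\|v\|_{E_\la}$.

By \eqref{eq:calc}, $Lv=\tilde P_\la\Op(\Sigma\tilde\varphi)\cP Z_\la+BZ_\la$ with $B\in\cN_\la$. Since $Lv$ has frequency $\la$, we have for all $w$,
\begin{equation}\label{eq:Lv}
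\Big|\int_I\<Lv,w\>\,dt\Big|\les\omega(I)\,(d_\la+\|v\|_V)\|w\|_V .
\end{equation}
Take $w$ with $Lw=0$, square, and sum over the intervals of a partition. This gives $\|v\|_V\les\|v(0)\|_2+\ep(d_\la+\|v\|_V)$, and the last term can be absorbed.

For the local energy norm we argue by duality. Let $G=\la^{n/2}\<\la(x-y(t))\>^{-\kappa}f$, where $y(t)$ is measurable and $\|f\|_{L^2L^2}\le1$. Choose a real $m$ with $m(D/\la)v=v$, and let $w$ solve $Lw=-m(D/\la)G$, $w(T)=0$. The dual of \eqref{eq:LE}, applied on each interval of a partition, gives $\|w\|_V\les\la^{(n-1)/2}$. Now
\[ \int_0^T\<v,G\>\,dt=\<v(0),w(0)\>+\int_0^T\<Lv,w\>\,dt, \]
and \eqref{eq:Lv} finishes the proof.
\end{proof}

\subsection{Global existence}
We apply Proposition \ref{prop:lin} to $Z=U$, with
\[ d_\la=\sum_\nu\min(1,\nu/\la)^{2n}\|U_\nu\|_{Y_\nu}. \]
The terms \eqref{eq:hi} satisfy \eqref{eq:force} by Corollary \ref{cor:tri}. So do the terms \eqref{eq:lo}, by Proposition \ref{prop:tri} and \eqref{eq:control2}, once we know that
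\[ \|m'(D/\la)(c(u)\pa u)\|_{Y_\la}\les d_\la . \]
To see this, decompose $\pa u$ into frequencies $\nu$. For $\nu\sim\la$ use Lemma \ref{lem:mult}. The other terms are placed in the component $v_0$, since at each time they are $O(\min(1,\la^{-1/2}b)d_\la)$ in $L^2$. For $\nu\ll\la$ this follows from \eqref{eq:moser} and \eqref{eq:holder}. For $\nu\gg\la$ it follows from $\|P_\nu c(u)\|_\infty\les\min(1,\nu^{-1/2}b)$.

For $1\le s\le n$ we have $\sum\la^sd_\la\les\sum\la^s\|U_\la\|_{Y_\la}$. The last sum is finite, because $u$ is an $H^\infty$ solution and $\|U_\la\|_{Y_\la}\les\<\la T\>^{1/2}\|U_\la\|_{L^\infty L^2}$. Hence, for small $\ep$,
\begin{equation}\label{eq:final}
\sum_\la\la^s\big(\|U_\la\|_{L^\infty L^2}+\la^{-(n-1)/2}\|U_\la\|_{L^2E_\la}\big)\les\|U(0)\|_{\dot B^s_{2,1}},\qquad1\le s\le n .
\end{equation}

Now fix $\ep$. The case $s=n/2-1$ shows that the left side of \eqref{eq:boot} is $O(\ep_0)$, and so at most $\ep/2$ when $\ep_0$ is small. That quantity is continuous in $T$ and is $O(\ep_0)$ at $T=0$. Therefore \eqref{eq:boot} and \eqref{eq:final} hold throughout the lifespan. The case $s=n/2$ bounds $\pa u$ in $L^\infty$, so the solution is global. This proves Theorem \ref{thm:main}(i).

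\subsection{Dependence on the data}
Join two smooth data in $\mathcal D$ by a line segment. Let $z$ be the derivative of the solution $u$ with respect to the parameter along the segment, and let $Z=(|D|z,\pa_tz)$. Then $\cP Z$ is a sum of terms $c(u)\pa u\,\pa z$, $c(u)z\nabla\pa u$ and $c(u)z\,\pa u\,\pa u$. By the Leibniz rule, it is also a sum of terms
\[ c(u)\pa u\,\pa z,\qquad\nabla\big(c(u)\pa u\,z\big),\qquad c(u)\pa u\,\pa u\,z . \]
We check \eqref{eq:force} with $d_\la=\sum_\nu\min(\la/\nu,\nu/\la)^2\|Z_\nu\|_{Y_\nu}$. The first two terms, and the commutator $[P_\la,M(u,D)]Z$, are covered by Corollary \ref{cor:tri}. For the third, \eqref{eq:c2}, \eqref{eq:E1}, and \eqref{eq:E3} or its dual give
\[ \|P_\la(c(u)\pa u\,\pa u\,z_\nu)\|_2\les\min(\la/\nu,\nu/\la)^2\,b^2\|Z_\nu\|_2 . \]
Summing Proposition \ref{prop:lin} in $\ell^2$, we obtain $\|Z\|_{L^\infty L^2}\les\|Z(0)\|_2$. Integration along the segment proves (ii).

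For (iii), put $\sigma=n/2-1$. Given data in $\mathcal D$, set $\gamma_\nu=\nu^\sigma\|U_\nu(0)\|_2$. For $\mu\ge1$ let $U^{[\mu]}$ correspond to the solution with data $(u_0^\mu,u_1^\mu)\in\mathcal D\cap H^\infty$, and let $\Delta_\mu=U^{[2\mu]}-U^{[\mu]}$. By (i) and (ii), uniformly in time,
\[ \|\Delta_\mu\|_{B^\sigma_{2,1}}\les\mu^\sigma\|\Delta_\mu\|_2+\mu^{-1}\|\Delta_\mu\|_{\dot B^{\sigma+1}_{2,1}}\les\sum_{\nu\le4\mu}\frac\nu\mu\,\gamma_\nu . \]
The right side is summable in $\mu$, uniformly on compact sets of data. So $U^{[\mu]}$ converges in $C_b(\R;B^\sigma_{2,1})$, uniformly on such sets. For fixed $\mu$, $U^{[\mu]}$ depends continuously on the data, by interpolation between (i) and (ii). Hence the limit does too. For smooth data the limit is the classical solution, by (ii). The convergence is strong enough to pass to the limit in \eqref{eq:main}, and the proof of Theorem \ref{thm:main} is complete. \qed

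\section{Geodesic completeness}\label{sec:4}
Uniform closeness of a metric to the Minkowski metric does not by itself control the affine parameter. We use the oscillation of $\pa u$ once more.

\begin{prop}\label{prop:geo}
For a solution as in Theorem \ref{thm:main}(i), every causal geodesic of the metric with inverse $g^{\alpha\beta}(u)$ is complete.
\end{prop}

\begin{proof}
Parametrize the geodesic as $(t,x(t))$. Its velocity $\dot x$ is bounded, so it exists for all $t$. Let $\tau$ be an affine parameter and let $\ell=\log|dt/d\tau|$. It suffices to show that $\ell$ is bounded. By the geodesic equations, $\ddot x$ and $\dot\ell$ are linear in $\pa u$, with coefficients smooth in $(u,\dot x)$. So $|\ddot x|\les\|\pa u\|_\infty$ and
\[ \dot\ell=\sum_\mu\big(m_t(D/\mu)U_\mu\big)(t,x(t)), \]
where $m_t(k)$ is a smooth function of $(u(t,x(t)),\dot x(t),k)$ supported in $|k|\sim1$.

Put $\Omega_t(k)=\dot x\cdot k-M(u(t,x(t)),k)$. Its eigenvalues are $(\dot x^j+g^j)k_j\mp|k|_u$. Causality means that $|(\dot x^j+g^j)k_j|\le|k|_u$ for all $k$. So for $|k|\sim1$ the eigenvalues have size $\gtrsim\rho^2$, where $\rho$ is the distance from $k$ to a certain line through the origin. For $0<\delta<1$ let $h_t=m_t(i\Omega_t+\delta)^{-1}$. Its derivatives of order $j$ in $(u,\dot x,k)$ are $O(\rho^{-2-2j})$. These are square integrable in $k$ for $j\le\kappa+2$, because $n-1>4\kappa+12$. Thus, uniformly in $\delta$,
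\[ \|h_t\|_{H^{\kappa+1}}\les1,\qquad\|\pa_th_t\|_{H^\kappa}\les\|\pa u\|_\infty . \]

Set $w_\mu(t)=\mu^{-1}(h_t(D/\mu)U_\mu)(t,x(t))$. By \eqref{eq:E2}, $|w_\mu|\les\mu^{n/2-1}\|U_\mu\|_2$. Differentiate $w_\mu$, substitute $\pa_tU_\mu=-iM(u,D)U_\mu+\cP U_\mu$, and freeze the coefficients of $M$ at $x(t)$. By \eqref{eq:E2} and \eqref{eq:c2},
\[ \big|\dot w_\mu+\delta\mu w_\mu-(m_t(D/\mu)U_\mu)(t,x(t))\big|\les\mu^{-1}\|\pa u\|_\infty\|U_\mu\|_{E_\mu}+b\,b_\mu . \]
Integrate over $[0,T]$, let $\delta\to0$, and sum in $\mu$. We find
\[ |\ell(T)-\ell(0)|\les\ep+\|\pa u\|_{L^2L^\infty}\sum_\mu\mu^{-1}\|U_\mu\|_{L^2E_\mu}. \]
The right side is bounded independently of $T$, by \eqref{eq:final} with $s=(n-1)/2$ and $s=(n-3)/2$. Negative times are treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
We use the classical reduction to wave coordinates \cite[Chapter VI]{CB}. The reduced equations for the difference $u$ between the spacetime metric $\mathbf g$ and the Minkowski metric have the form \eqref{eq:main}. At $t=0$ take
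\[ \mathbf g_{00}=-1,\qquad\mathbf g_{0j}=0,\qquad\mathbf g_{ij}=\bar g_{ij},\qquad\pa_t\mathbf g_{ij}=-2\bar k_{ij}, \]
and determine $\pa_t\mathbf g_{0\alpha}$ from the wave coordinate condition. These last components are linear in $(\nabla\bar g,\bar k)$, with coefficients smooth in $\bar g$. Since $\dot B^{n/2}_{2,1}$ is stable under smooth compositions and acts by multiplication on $\dot B^{n/2-1}_{2,1}$, the data satisfy \eqref{eq:small} when $\ep_0$ is small.

Theorem \ref{thm:main} gives a global smooth solution with $\|u\|_\infty\les\ep_0$. By the constraints and the Bianchi identity, the wave coordinate condition propagates, so $\mathbf g$ is Ricci flat. The slices $t=\text{const}$ are Cauchy hypersurfaces, because causal curves have bounded coordinate speed. By Proposition \ref{prop:geo} the spacetime is causally geodesically complete. It is therefore inextendible, and so it is the maximal development.
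\end{proof}

\end{document}
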